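# Checkerboard ordering from $p$-orbital Fermi surfaces at arbitrarily weak interaction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study spinless fermions in the $p_x$ and $p_y$ bands of a square optical lattice, at half filling and without transverse hopping. We prove that every sufficiently weak nonzero onsite interaction $g$ produces checkerboard order at positive temperature. The order is a charge density wave for attraction and an orbital density wave for repulsion. In units of the hopping $t$, the transition temperature and the ground-state order parameter both equal $\exp[-(1+o(1))2\pi t/|g|]$, so the exponent given by the random-phase approximation is exact. The proof compares the system with a model whose long-wavelength interaction has been weakened. That model has a convergent expansion below the transition temperature of the original one, and reflection positivity turns the comparison into long-range order.

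## I. Introduction

Fermions in the $p$ bands of an optical lattice have quasi-one-dimensional, strongly nested Fermi surfaces. Zhang, Li, and Liu [1] used the random-phase approximation (RPA) and mean-field theory to predict that an arbitrarily weak interaction turns this nesting into a charge density wave (CDW) or an orbital density wave (ODW). The order is strongest at half filling, where it forms a checkerboard. The same pattern had been found at strong repulsion [2]. Quantum Monte Carlo studies later located an Ising transition at intermediate coupling [3,4]. Reference [3] also gave bosonization arguments for order at every coupling, and noted that the weak-coupling limit is beyond direct simulation.

Proofs of fermionic order have generally relied on some further ingredient. Examples are one immobile species [5], strong coupling [6,7], an added exchange interaction [8], and a large number of flavors [9,10]. We know of no earlier proof for the $p$-orbital model at weak coupling. The obstacle is that the energy gained by ordering is smaller than every power of $g$, while perturbation theory diverges at the scale where order sets in.

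In the present work, we prove the weak-coupling instability at half filling and zero transverse hopping, and we bound its energy scale from both sides. The tools are the fermionic renormalization group [11–14] and chessboard estimates [15]. Treating the long-wavelength interaction separately is an idea from the theory of Kac potentials [16]. The new step is a comparison model that is perturbatively stable, yet gives the disordered configurations essentially at least their true weight.

## II. System and model

Consider an $L\times L$ periodic lattice with $L$ even, and the Hamiltonian

$$
H=t\sum_{\mathbf r,\alpha}\big(c^\dagger_{\alpha,\mathbf r+\mathbf e_\alpha}c_{\alpha,\mathbf r}+\mathrm{h.c.}\big)+g\sum_{\mathbf r}\big(n_{x,\mathbf r}-\tfrac12\big)\big(n_{y,\mathbf r}-\tfrac12\big),\tag{1}
$$

where $\alpha=x,y$. This is the model of Ref. [1] with $t_\parallel=t$, $t_\perp=0$, and chemical potential $g/2$. The $p_x$ atoms move along rows and the $p_y$ atoms along columns. We call both *chains*, and we use units with $2t=1$.

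The operator

$$O=\sum_{\mathbf r}(-1)^{r_x+r_y}\big(n_{x,\mathbf r}-\operatorname{sgn}(g)\,n_{y,\mathbf r}\big)$$

measures CDW order for $g<0$ and ODW order for $g>0$. With $\beta=1/T$ and $\Omega=\beta L^2$, define

$$
p(h)=\lim_{L\to\infty}\Omega^{-1}\ln\operatorname{Tr}e^{-\beta(H-hO)},\qquad m(T)=p'(0^+).
$$

At $T=0$, $p$ is minus the ground-state energy per site. If $m>0$, there are two equilibrium states with opposite checkerboard patterns.

The particle-hole transformation $c_{\alpha,\mathbf r}\to(-1)^{r_\alpha}c^\dagger_{\alpha,\mathbf r}$ on any one chain preserves the hopping. Applying it to suitable chains, we may take $g>0$ and write the interaction and field terms as

$$
-g\sum_{\mathbf r}s_xs_y-h\sum_{\mathbf r}(s_x+s_y),\qquad s_\alpha=\sigma\,(n_\alpha-\tfrac12),\quad \sigma=(-1)^{r_\alpha}.
$$

We now pass to world lines, as in Ref. [3]. Expanding the trace in the hopping gives periodic trajectories $s_\alpha(z)$, with $z=(\tau,\mathbf r)$ and weight $\frac12d\tau$ per jump. Signs arise only from trajectories that wind around a chain. Let $\nu$ be the positive measure on trajectories with zero net winding on every chain, and put

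$$
Z[\mathcal F]=\int e^{\mathcal F(s)}d\nu,\qquad \mathcal A=g\langle s_x,s_y\rangle,\qquad M_\alpha=\langle1,s_\alpha\rangle,\qquad M=M_x+M_y .
$$

Here $\langle\cdot,\cdot\rangle$ includes the sum over sites and the integral over time.

The quantity $Z[\mathcal A+hM]$ lies between the partition functions of open chains and of periodic hard-core bosons. Both differ from Eq. (1) by boundary terms, so

$$p(h)=\lim_{L\to\infty}\Omega^{-1}\ln Z[\mathcal A+hM].$$

In the variables $s$, the probability measure $\mathbb P\propto e^{\mathcal A}\nu$ is invariant under translations, axis reflections, exchange of the axes, and $s\to-s$. Odd shifts and bond reflections along $\alpha$ are combined here with the particle-hole transformation of the $\alpha$ chains.

The measure $\mathbb P$ is also reflection positive. For two opposite planes cutting bonds, condition on all jumps across them. A particle leaving one side is a hole leaving the other, so the two halves become independent and have mirror-image laws. For two opposite time planes, condition on the configurations there and on the net flow in each half period through one bond of each chain. The same conclusion follows.

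## III. Fermi surface instabilities

Without interaction, the pressure in a staggered field $\mu$ is

$$p_0(\mu)=2T\int_{-\pi}^{\pi}\frac{dk}{2\pi}\ln\Big[2\cosh\frac{\sqrt{\cos^2k+\mu^2}}{2T}\Big].$$

For $0\le\mu,T\le1$, it satisfies

$$
p_0(\mu)-p_0(0)=\mu^2\Big[\frac1\pi\ln\frac1{\max(\mu,T)}+O(1)\Big].\tag{2}
$$

Thus $\chi^0\simeq\pi^{-1}\ln(1/T)$, and the RPA susceptibility $2\chi^0/(1-g\chi^0)$ diverges at a temperature of order

$$\Delta=e^{-2\pi t/|g|}=e^{-\pi/g}.$$

Our main result is that this is the true scale.

**Theorem.** *For every $\epsilon>0$ there is $g_0>0$ such that the following holds for the model (1) with $0<|g|<g_0$.*

1. *If $0\le T\le\Delta^{1+\epsilon}$, then $\Delta^{1+\epsilon}\le m(T)\le\Delta^{1-\epsilon}$.*
2. *If $T\ge\Delta^{1-\epsilon}$, then $m(T)=0$.*

*In particular, with $T_c=\sup\{T:m(T)>0\}$,*

$$\lim_{g\to0}|g|\ln T_c=\lim_{g\to0}|g|\ln m(0)=-2\pi t .$$

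To construct the comparison model, let $R$ be an even integer nearest to $\Delta^{-3/4}$. Let $K(z)$ be a normalized product of three copies of a fixed smooth, even, nonnegative bump, scaled to have support in $|z_i|\le R/2$. Set

$$
u=K*(s_x+s_y),\qquad \mathcal E(u)=\sum_{I\ne\emptyset}\big\|R^{|I|}\partial_Iu\big\|_2^2 .
$$

Here $I$ runs over subsets of the three directions, and $\partial_I$ is the corresponding product of a time derivative and lattice differences. For a box $Q$ with sides between $4R$ and $8R$,

$$
2|Q|\,(\max_Qu-\min_Qu)^2\le c_1\mathcal E_Q(u),\tag{3}
$$

where $\mathcal E_Q$ is restricted to $Q$ and $c_1$ is an absolute constant. To see this, subtract the mean of $u$ and apply the one-dimensional bound $\sup|f|^2\le2\operatorname{avg}(|f|^2+|8R\,\partial f|^2)$ in each direction. The Poincaré inequality controls the remaining undifferentiated term.

Fix a small $\eta\le\min(\epsilon/3,1/20)$. We use two choices of parameters:

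$$
\text{(I)}\quad h_*=\Delta^{1+\eta},\ \ \delta=2\eta;\qquad\qquad\text{(II)}\quad h_*=\Delta^{1-\eta},\ \ \delta=0 .
$$

Define

$$
\begin{aligned}
\mathcal A'&=\mathcal A-\delta g\langle K*s_x,K*s_y\rangle+\tfrac14\delta gc_1\mathcal E(u),\\
\mathcal A^\circ&=\mathcal A'-(1-\delta)gM_xM_y/\Omega,\\
p^\circ(\mu)&=\Omega^{-1}\ln Z[\mathcal A^\circ+\mu M].
\end{aligned}\tag{4}
$$

The function $p^\circ$ is even, convex, and 1-Lipschitz.

The first correction in $\mathcal A'$ weakens the interaction at long wavelengths, and the second rewards variation on the scale $R$. Since $R\ll1/\Delta$, this reward does not create a new instability. Since $R^{-3}\ll\Delta^2$, the fluctuations of the modified modes carry less free energy than the condensation energy.

From now on $g$ is small, and $L\to\infty$ through multiples of $8R$ at fixed $g$ and $T$. Constants $C$ may depend on $\eta$, but not on $g$, $T$, or $L$.

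**Proposition.** *There is an absolute constant $c_0>0$ such that, in both cases and for $0<T\le c_0$, the following holds.*

*(a) If $\mu\ge\mu'\ge0$ and $\max(\mu',T)\ge h_*$, then, uniformly in these parameters,*

$$|p^\circ(\mu)-p^\circ(\mu')-p_0(\mu)+p_0(\mu')|\le C\mu^2+o_L(1).$$

*(b) Let $0\le\mu\le c_0$ and $\max(\mu,T)\ge h_*$. In the measure with exponent $\mathcal A^\circ+\mu M$, every real function $\phi(z)$ with $|\phi|\le1$ satisfies*

$$\operatorname{Var}\langle\phi,s_\alpha\rangle\le C\Omega h_*^{-1/10}.$$

The proof is given in Appendices A and B. By Eq. (2), part (a) implies

$$
p^\circ(\mu)-p^\circ(\mu')\le\mu^2\big[\pi^{-1}\ln(1/h_*)+C\big]+o_L(1).\tag{5}
$$

Two inequalities connect $p^\circ$ to the physical model. First, $M_xM_y\le M^2/4$, and a Gaussian integral over one uniform field gives

$$
\Omega^{-1}\ln Z[\mathcal A'+hM]\le\sup_\mu\Big[p^\circ(\mu)-\frac{(\mu-h)^2}{(1-\delta)g}\Big]+o_L(1).\tag{6}
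$$

Second, apply Jensen's inequality in the measure of part (b), where both densities have a common constant mean $\bar s$. The mean contributes $\Omega(g\bar s^2-2\mu\bar s)\ge-\Omega\mu^2/g$ to the expectation of $\mathcal A-\mathcal A^\circ-\mu M$. The Fourier coefficients of the quadratic form $\mathcal A-\mathcal A^\circ$ have absolute sum at most $C(1+\delta\Omega R^{-3})$. Part (b), applied to sines and cosines, bounds the fluctuation of each mode. Therefore

$$
p(0)\ge p^\circ(\mu)-\mu^2/g-C\delta R^{-3}h_*^{-1/10}-o_L(1).\tag{7}
$$

## IV. Checkerboard order at low temperature

We use case (I), with $0<T\le h_*$, and put $\mu_1=h_*/g$.

At $h=0$, the supremum in Eq. (6) is at most $p^\circ(h_*)+o_L(1)$. For $|\mu|\le h_*$ this follows from monotonicity. For larger $|\mu|$ it follows from Eq. (5), because $1+\eta+Cg<(1-2\eta)^{-1}$.

On the other hand, Eq. (2) and part (a) give

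$$
p^\circ(\mu_1)-p^\circ(h_*)-\mu_1^2/g\ge\mu_1^2\big[\eta/g-C\ln(1/g)\big]-o_L(1).
$$

The error term in Eq. (7) is $O(\Delta^{9/4-(1+\eta)/10})$, which is much smaller than $\mu_1^2$. Hence, for large $L$,

$$
Z[\mathcal A']\le e^{-2\mu_1^2\Omega}\,Z[\mathcal A].\tag{8}
$$

Tile space-time with cells of size $4R\times4R\times\tau_0$, where $\tau_0\in[4R,8R]$ and $\beta/\tau_0$ is even. The *core* of a cell is the central $3R\times3R$ square on its middle time slice. Call a cell *good* if $u>\mu_1$ throughout its core, or $u<-\mu_1$ throughout its core. Otherwise call it *bad*. This event depends only on the trajectories inside the cell and is symmetric under the reflections of the cell.

In a bad cell, $|u|\le\mu_1+\max_Qu-\min_Qu$. If all cells are bad, Eq. (3) therefore gives $\|u\|_2^2\le2\mu_1^2\Omega+c_1\mathcal E(u)$. It follows that

$$
\mathcal A-\mathcal A'\le\tfrac14\delta g\big[\|u\|_2^2-c_1\mathcal E(u)\big]\le\mu_1^2\Omega .
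$$

Together with Eq. (8), this proves

$$
\mathbb P(\text{all cells are bad})\le e^{-\mu_1^2\Omega}.\tag{9}
$$

The chessboard estimate [15] applies to a reflection-positive measure with an even number of cells in each direction. It bounds the probability that $n$ given cells are bad by the probability in Eq. (9) raised to the power $n/(\text{number of cells})$.

Now fix one time layer and include the cells shifted by $2R$ in either or both spatial directions. These form four tilings. Among any $n$ cells, at least $n/4$ belong to one tiling, so all $n$ are bad with probability at most $w^n$, where

$$
w=e^{-R^3\mu_1^2}\ll\mu_1^2 .
$$

The last inequality holds because $R^3\mu_1^2\ge\Delta^{-1/4+2\eta}$.

The cores cover the plane, and neighboring cores overlap. Neighboring good cells thus have the same sign. If two cells are not joined by a path of good cells, then one of them is bad or a closed contour of bad cells separates them. The contour either surrounds one of the two cells or winds around the torus. For large $L$, the Peierls count bounds the total probability by

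$$
C\sum_{n\ge1}n(8w)^n+CL^2\sum_{n\ge L/2R}(8w)^n\le Cw .
$$

Any two points of the slice therefore satisfy $u(z)u(z')\ge\mu_1^2$, except with probability $Cw$. Let $\bar u$ be the spatial average of $u$ on this slice. Since $|u|\le1$, we obtain $\mathbb E\,\bar u^2\ge\mu_1^2/2$. By the symmetry $s\to-s$,

$$\mathbb P(\bar u\ge\mu_1/2)\ge\mu_1^2/8 .$$

It remains to return to the pressure. The factor $e^{hL^2\bar u}$ represents a spatially uniform field $hK_0(\tau)$, where $K_0$ is the normalized time factor of $K$. Bound the partition function in this field by that of periodic hard-core bosons, and apply Hölder's inequality for traces. This gives, for $h>0$,

$$
\frac{h\mu_1}2\le\limsup_{L\to\infty}L^{-2}\ln\mathbb E\,e^{hL^2\bar u}\le\int d\tau\,\big[p(hK_0(\tau))-p(0)\big].
$$

Dividing by $h$ and letting $h\to0$ yields

$$m(T)\ge\mu_1/2\ge\Delta^{1+\epsilon}.$$

By convexity, $p(h)-p(0)\ge h\mu_1/2$ for all $h>0$. This inequality survives the limit $T\to0$, which proves the lower bound of the theorem.

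## V. Upper bounds and the normal phase

We now use case (II), in which $\mathcal A'=\mathcal A$. For $T\le c_0$, take $\mu'=h_*$ if $T<h_*$, and $\mu'=0$ otherwise. Equation (5) and monotonicity give

$$p^\circ(\mu)-p^\circ(\mu')\le(1-\eta/2)\mu^2/g+o_L(1)$$

for every real $\mu$. Combining Eq. (6) with Eq. (7) at $\mu'$, we find

$$
p(h)-p(0)\le\frac1g\Big(\frac{2h^2}\eta+\mu'^2\Big).\tag{10}
$$

For $h_*\le T\le c_0$, this gives $m(T)=0$. For $T<h_*$, including $T=0$, set $h=h_*$. Convexity then gives $m(T)\le Ch_*/g\le\Delta^{1-\epsilon}$.

For $T>c_0$, the free propagator has bounded $L^1$ norm. One application of Eq. (B1) below shows that $p$ is analytic near $h=0$, so again $m=0$. This completes the proof of the theorem.

## VI. Experimental realization

Equation (1) describes one hyperfine state with a filled $s$ band and half-filled $p$ bands, in the limit of negligible transverse tunneling [1]. It also describes two spin states in a fully anisotropic spin-dependent lattice [3]. The theorem shows that neither system has a threshold interaction for checkerboard order. It also shows that fluctuations can change the RPA transition temperature only by a factor $e^{o(t/|g|)}$.

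We have not determined that factor, and the proof gives no useful numerical value of $g_0$. Experiments at intermediate coupling should be guided by Refs. [3,4]. The stripe and liquid-crystal phases proposed in Ref. [1], and the case $t_\perp\ne0$, are not covered, because our reflection positivity argument does not apply to them.

## Appendix A: Validity of RPA

Here we bound the RPA series of the comparison model. Appendix B shows that it dominates the exact effective interaction.

On one chain, let $D_0=-i\omega+\cos k$. Choose a smooth nonincreasing $f$ that equals 1 on $[0,1]$ and 0 on $[2,\infty)$. With $\gamma=25^{10}$, set

$$
\lambda_j=\gamma^{-j},\quad f_0=1,\quad f_j=f(|D_0|/\lambda_j)\ \ (j\ge1),\quad S_j=f_j/D_0,\quad G^0_j=S_j-S_{j+1}.
$$

We use only scales with $\lambda_j\ge4\max(h_*,T)$, so $j\le C/g$. Integration by parts and Poisson summation give

$$
|G_j^0(z)|\le C\lambda_j(1+\lambda_j|z|)^{-5},\qquad|S_j(z)|\le C\lambda_j .\tag{A1}
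$$

Let $\Pi_j=\operatorname{diag}(\Pi_j^x,\Pi_j^y)$, where $\Pi_j^\alpha$ is supported on the $\alpha$ chain through the origin and equals

$$
\Pi_j^\alpha(z)=-(-1)^{r_\alpha}\big[S_0(z)S_0(-z)-S_j(z)S_j(-z)\big].
$$

Put $\pi_j=\Pi_{j+1}-\Pi_j$. Write $\mathcal A^\circ=\frac12\langle s,J^\circ s\rangle$ and $\mathcal A'=\frac12\langle s,J's\rangle$. The RPA vertex is

$$U_j=J^\circ(1-\Pi_jJ^\circ)^{-1}.$$

We use $\|\cdot\|$ for the $L^1$ norm of a kernel. We also use $|F|_\alpha$ for the largest $L^1$ norm of $F$ on a single $\alpha$ chain, including the time integral. Note that $|F*F'|_\alpha\le|F|_\alpha\|F'\|$.

**Lemma.** *Uniformly in $j$,*

$$
\|U_j\|\le Cg,\qquad|U_j^{\alpha\alpha}|_\alpha\le Cg^2,\qquad\widehat U_j(0)=0 .\tag{A2}
$$

*The same holds if $J^\circ$ is multiplied by a complex number of modulus at most one.*

*Proof.* For $i<j$, Eq. (A1) and Plancherel's identity give

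$$
\|\Pi_j^\alpha-\Pi_i^\alpha\|\le\|S_i-S_j\|_2^2+2\|S_i-S_j\|\sup|S_j|\le\frac1\pi\ln\frac{\lambda_i}{\lambda_j}+C.\tag{A3}
$$

Each Fermi point contributes $1/2\pi$ to the coefficient. Replacing the frequency sum by an integral costs $O(T/\lambda_n)$ on scale $n$, which is summable.

The kernel $J^\circ$ is $J'$ with its zero Fourier mode deleted, and the same is true of the corresponding RPA vertices. This gives $\widehat U_j(0)=0$ and changes norms by at most a factor of two. For the first bound, it thus suffices to show that $\sum_n\|X^n\|\le C$, where $X=\Pi_jJ'$. In case (II) this follows at once from Eq. (A3).

In case (I), write $J'=g(\mathsf P+\delta Y)$, where $\mathsf P$ exchanges the two orbitals. The kernel $Y$ is smooth on the scale $R$ and has range $O(R)$. Its norm is bounded by an absolute constant, and $\widehat Y(0)=-\mathsf P$.

Let $\lambda_i$ be the largest scale below $g/R$. If $j\le i$, then $\|X\|<0.9$ for small $\eta$, and we are done. Otherwise split $\Pi_j=\Pi_i+B$. By Eq. (A3), up to $o_g(1)$,

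$$
g\|\Pi_i^\alpha\|\le\tfrac34,\qquad g\|B^\alpha\|\le\tfrac14+\eta .
$$

The Fourier transform of $B^x*B^y$ is supported within $O(\lambda_i)$ of the four points $v$ with zero frequency and spatial momentum in $\{0,\pi\}^2$. Take smooth multipliers $\Phi_v$ of width $O(\lambda_i)$ whose sum is 1 on this support. They satisfy $\|\Phi_v\|\le C$. Fix an even $n$ and consider three contributions to $X^n$.

*Away from the four points.* The factor $1-\sum_v\Phi_v$ annihilates every product containing both $B^x$ and $B^y$. The products lacking $B^y$ are bounded entrywise by the $n$th power of a nonnegative $2\times2$ matrix. The square of that matrix has norm at most $\frac34(1+\eta)+O(\delta)+o_g(1)<0.8$. Products lacking $B^x$ obey the same bound. The total is at most $C(0.8)^{n/2}$.

*Near $v=0$.* Since $R\lambda_i\le g$, we have $\|\Phi_vY-\widehat Y(v)\Phi_v\|\le Cg$ for every $v$. At $v=0$, this replaces $J'$ by $(1-\delta)g\mathsf P$. The contribution is at most

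$$C[(1-2\eta)(1+\eta)]^n+o_g(1).$$

*Near $v\ne0$.* Here $\widehat Y(v)=o_g(1)$, so $X^n$ may be replaced by $(g^2\Pi_j^x*\Pi_j^y)^{n/2}$. Choose $\alpha$ with $v_\alpha=\pi$. For $l\ge1$,

$$
\widehat\pi_l^\alpha(v)=-\int\frac{dk\,d\omega}{(2\pi)^2}\frac{f_l^2-f_{l+1}^2}{(\cos k-i\omega)^2}+O(T/\lambda_l)=O(\lambda_l+T/\lambda_l),
$$

because the angular integral at each Fermi point vanishes to leading order. Also, $\|\Phi_v\pi_l^\alpha-\widehat\pi_l^\alpha(v)\Phi_v\|\le C\lambda_i/\lambda_l$. Summing over $l<i$ gives $\|\Phi_v\Pi_i^\alpha\|\le C$. We may therefore replace $g\Pi_j^\alpha$ by $gB^\alpha$. The contribution is at most

$$C[(\tfrac14+\eta)(1+\eta)]^{n/2}+o_g(1).$$

The constants in front of these three powers do not depend on $n$. Choosing $n$ large and then $g$ small gives $\|X^n\|\le1/2$. Since $\|X\|\le C$, the series converges as required.

Finally, Eq. (A1) gives $|\pi_l^y|_x\le C\lambda_l$, so $|\Pi_j^y|_x\le C$. We also have $|J^{\circ xx}|_x\le Cg/R\le g^2$. The identity

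$$
U^{xx}=J^{\circ xx}+J^{\circ xx}\Pi^xU^{xx}+J^{\circ xy}\Pi^yU^{yx}
$$

now proves the second bound for $\alpha=x$. The case $\alpha=y$ is symmetric. ∎

## Appendix B: Derivation of the effective action

### 1. One integration step

For an even Grassmann functional $V$, let $|V_{[n]}|$ be the $L^1$ norm of its $n$-leg kernel with one leg fixed, maximized over that leg. Put $\|V\|_{(\rho)}=\sum_{n\ge2}\rho^n|V_{[n]}|$. A covariance $G$ has determinant constant $\kappa$ if

$$|\det[(v_a\cdot v_b')G(z_a,z_b')]_{a,b\le n}|\le\kappa^{2n}$$

for all $n$, all points, and all unit vectors $v_a,v_b'$.

We use the following standard theorem [11,12]. Expand

$$W(V,G)=\ln\int dP_G(\xi)\,e^{V(\psi+\xi)}=\sum_{n\ge1}W_n$$

in powers of $V$. Then, with a universal constant $c$,

$$
\|W_n\|_{(\rho)}\le\big(c\|G\|/\kappa^2\big)^{n-1}\|V\|^n_{(\rho+c\kappa)} .\tag{B1}
$$

The field-independent part of $W_n$ is at most $c\Omega$ times the right side. Determinant constants are subadditive, and a Gram representation supplies one. The full propagator $S_0$ has $\kappa\le C$ [12]. At coinciding points we give $S_0$ the mean of its one-sided limits, so that $s=\sigma\bar\psi\psi$. This only adds a Gram matrix.

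At step $j$, all covariances will have $\kappa^2\le C\lambda_j$, and those inserted in $W$ will have $\|G\|\le C/\lambda_j$. Define

$$\|V\|_j=\lambda_j^{-2}\|V\|_{(b\lambda_j^{1/2})},$$

with the constant $b$ so large that $c\kappa\le b\lambda_j^{1/2}/4$. Denoting the part with at least $l$ legs by the subscript $\ge l$, we obtain

$$
\|(W_1)_{\ge l}\|_{j+1}\le\gamma^2(2/\sqrt\gamma)^l\|V_{\ge l}\|_j,\qquad\|W_n\|_{j+1}\le C^n\|V\|_j^n .\tag{B2}
$$

Since $W$ is analytic in $V$ and $G$, Cauchy's formula bounds its variation with either argument.

### 2. The flow

Let $Z_F$ be the periodic *fermionic* partition function with exponent $\mathcal A^\circ+\mu M$. We compare it with $Z$ in Sec. B 6. Put $c_0=\lambda_1/4$. For $\mu,T\le c_0$, let $N$ be the largest integer with $\max(\mu,T)\le\lambda_N/4$.

Set $D=D_0-\mu\sigma$, $V_0=\mathcal A^\circ$, and $\Sigma_0=\Xi_0=0$. For $j\le N$, define

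$$
\begin{aligned}
\Xi_{j+1}&=\Xi_j+f_j\Sigma_j,\\
G_j&=(f_j-f_{j+1})(D-\Xi_{j+1})^{-1},\\
W(V_j,G_j)&=E_j+\bar\psi\Sigma_{j+1}\psi+V_{j+1}.
\end{aligned}\tag{B3}
$$

Here $E_j$ is a constant and $V_{j+1}$ has at least four legs. In the last step, $f_{N+1}$ is replaced by zero.

Each step absorbs the quadratic term into the covariance, as in Ref. [13], and then integrates one slice. Number conservation on each chain makes $\Sigma_j$ diagonal in the chain index. It couples $k$ only to $k$ and $k+\pi$, so it commutes with the cutoffs. Thus

$$
\ln\frac{Z_F}{Z_{\rm free}}=\sum_{\rm chains}\operatorname{Tr}\ln(1-\Xi_{N+1}D^{-1})+\sum_{j=0}^NE_j .\tag{B4}
$$

Initially this is an identity of formal power series in the interaction. All bounds below remain valid when the interaction is multiplied by a complex number in the unit disk, and $Z_F$ is entire in that number. The identity therefore holds at the actual coupling.

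For $j\le N$, we construct $V_j$ and $\Sigma_j$ as analytic functions of $\mu$ in the disk $\mathbb D_j=\{|\mu|\le\lambda_j/4\}$.

### 3. Self-energies and covariances

The interaction has range $R$, so ordinary moments of its kernel are large. We use dipole moments instead. Let $\ell$ be the smallest nonzero bosonic momentum in one of the three directions. Set

$$V^\ell=V(e^{i\ell z}\bar\psi,e^{-i\ell z}\psi),\qquad G^\ell=e^{i\ell z}Ge^{-i\ell z},\qquad\partial_\ell V=(V^\ell-V)/|\ell|,$$

and define $\partial_\ell G$ in the same way. Then $W(V^\ell,G^\ell)=W(V,G)^\ell$, and $\partial_\ell$ annihilates density-density interactions. For two-leg kernels, $\sum_\ell\|\partial_\ell\Sigma\|$ is comparable to the first absolute moment. Define

$$
\zeta_j=\sup_{\mathbb D_j}\Big(\|\Sigma_j\|/\lambda_j+\sum_\ell\|\partial_\ell\Sigma_j\|\Big),\qquad\bar\zeta_j=\sum_{i\le j}\zeta_i .
$$

At $\mu=0$, the symmetries in Sec. II make $\Sigma_i$ a convolution along its chain. Particle-hole and reflection symmetry give

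$$\Sigma_i(\tau,x)=-(-1)^x\Sigma_i(-\tau,-x),\qquad\Sigma_i(\tau,x)=\Sigma_i(\tau,-x).$$

Consequently,

$$
\sum_x\int_{-\beta/2}^{\beta/2}e^{\pm i\pi x/2}\,\Sigma_i(\tau,x)\,d\tau=0 .\tag{B5}
$$

For $\mu\neq0$, the Schwarz lemma gives $\|\Sigma_i(\mu)-\Sigma_i(0)\|\le8\zeta_i|\mu|$.

Take $1\le j<N$ and $\mu\in\mathbb D_{j+1}$. Let $F$ be $D^{-1}$ times a smooth cutoff on scale $j$, supported in $\lambda_{j+1}/2\le|D_0|\le4\lambda_j$. On this support, $f_i=1$ for $i<j$.

Apart from factors of $\sigma$, the kernel $F$ is a sum of the waves $e^{\pm i\pi x/2}$ times envelopes. The envelopes have $L^1$ norm $O(1/\lambda_j)$, and their gradients have $L^1$ norm $O(1)$. Subtracting Eq. (B5) from the convolution and using the first moment gives, for $i\le j$,

$$
\|\Sigma_iF\|+\lambda_j\|\partial_\ell(\Sigma_iF)\|\le C\zeta_i .
$$

For the second term we used $\partial_\ell(\Sigma F)=(\partial_\ell\Sigma)F^\ell+\Sigma\,\partial_\ell F$. The kernel $\lambda_j\partial_\ell F$ has the same form as $F$.

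If $\bar\zeta_j$ is small, the Neumann series for $G_j$ now yields

$$
\|G_j\|+\lambda_j\|\partial_\ell G_j\|\le\frac C{\lambda_j},\qquad\|G_j-G_j^0\|\le\frac{C\theta_j}{\lambda_j},\qquad\theta_j=\bar\zeta_j+\frac{|\mu|}{\lambda_j}.\tag{B6}
$$

Each of these operators equals $P\,G\,P$, where $P$ projects onto a momentum region of volume $O(\lambda_j^2)$. This is a Gram representation with $\kappa^2\le C\lambda_j^2\|G\|$.

For $j=0$ there is no self-energy. The symbols of $G_0-G_0^0$ and $\partial_\ell G_0$ are absolutely integrable, which gives the same conclusions.

The bounds on $\|G_N\|$ and its determinant constant follow in the same way. If $\mu\ge T$, the mass makes $D^{-1}$ smooth on the scale $\lambda_N$, for any real field in $[\mu/2,\mu]$. If $\mu<T$, insert a smooth cutoff that vanishes for $|\omega|\le2T$ and equals 1 at all fermionic frequencies. In that case the last step is analytic for complex fields of modulus at most $T$.

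### 4. Induction over scales

Let $\mathcal U_j=\frac12\langle s,U_js\rangle$ and

$$d_j=\max_{i\le j}\sup_{\mathbb D_i}\|V_i-\mathcal U_i\|_i .$$

Assume that $d_j$ and $\lambda_i\|\partial_\ell V_i\|_i$, for $i\le j$, are at most $g^{3/2}$, and that $\bar\zeta_j\le g^{1/3}$. We improve all three bounds to complete the induction. By Eq. (A2), $\|V_j\|_j\le Cg$.

*Irrelevant terms.* Equation (B2) gives

$$
\begin{aligned}
\|(V_{j+1})_{\ge6}\|_{j+1}&\le(64/\gamma)\|(V_j)_{\ge6}\|_j+Cg^2,\\
\lambda_{j+1}\|\partial_\ell V_{j+1}\|_{j+1}&\le(16/\gamma)\lambda_j\|\partial_\ell V_j\|_j+C\|(V_j)_{\ge6}\|_j+Cg^2 .
\end{aligned}
$$

For the second line, apply Cauchy's formula along $(V_j,G_j)+y\lambda_j(\partial_\ell V_j,\partial_\ell G_j)$. The point $y=|\ell|/\lambda_j$ is the transformed pair. At first order, changing the covariance affects terms with four or more legs only through $(V_j)_{\ge6}$. Both quantities vanish initially, so both remain $O(g^2)$.

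*Two-leg terms.* The Hartree contraction of $\mathcal U_j$ vanishes. Indeed, $\sigma(z)G_j(z,z)$ is constant by translation symmetry, and $\widehat U_j(0)=0$.

The Fock contraction joins two points of the same chain. By Eq. (A2), its norm is $O(g^2\lambda_j)$ and its $\partial_\ell$ norm is $O(g^2)$. The remaining terms come from $V_j-\mathcal U_j$ or from higher orders. Hence

$$
\zeta_{j+1}\le C(d_j+g^2),\qquad\bar\zeta_{j+1}\le C(d_j/g+g).\tag{B7}
$$

*Four-leg terms.* We follow the Wick-ordered vertex and separate its ladder part, as in Ref. [14]. Let $Q_j$ be the quartic part of $\int dP_{S_j}(\xi)V_j(\psi+\xi)$. It differs from the quartic part of $V_j$ by $O(g^2)$, and $Q_0=\mathcal U_0$.

In computing $Q_{j+1}$, the first-order term equals $Q_j+O(g^2\theta_j)$, because $S_{j+1}+G_j^0=S_j$. In the second-order term, replacing $V_j$ by $\mathcal U_j$ and $G_j$ by $G_j^0$ costs $O(gd_j+g^2\theta_j)$. Higher orders cost $O(g^3)$.

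What remains are graphs with two vertices $\mathcal U_j$ and two fermion lines. At least one line is a $G_j^0$ joining the vertices. The other is bounded pointwise by $C\lambda_j$. Each vertex has two density ends, and there are five possibilities.

1. One line contracts a vertex with itself. The Hartree term vanishes, and the Fock term gives $O(g\cdot\lambda_j^{-1}\cdot g^2\lambda_j)=O(g^3)$.

2. Both lines join the vertices and meet a single end of each. These bubbles sum exactly to $\frac12\langle s,U_j\pi_jU_js\rangle$, which equals $\mathcal U_{j+1}-\mathcal U_j+O(g^3)$.

3. The lines meet a single end of one vertex and both ends of the other. The latter vertex lies on one chain. The bound is $C\|U_j\|\,|U_j^{\alpha\alpha}|_\alpha\|G_j^0\|\lambda_j=O(g^3)$.

4. The lines meet both ends of both vertices and carry the same orbital. Once the first vertex is placed, the ends of the second lie on prescribed parallel chains. The preceding bound applies again.

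5. The lines meet both ends of both vertices and carry different orbitals. One line runs along a row and the other along a column. Fixing the displacement across each vertex then fixes their relative spatial position. Only one time integral remains, so Eq. (A1) gives the bound
$$C\|U_j\|^2\lambda_j\sup_x\int|G_j^0(\tau,x)|\,d\tau=O(g^2\lambda_j).$$

Using Eq. (B7), we conclude that

$$
|Q_{j+1}-\mathcal U_{j+1}|\le|Q_j-\mathcal U_j|+Cgd_j+Cg^2\big(g+\lambda_j+|\mu|/\lambda_j\big).
$$

Fix $\mu\in\mathbb D_n$ and sum over $j<n$. The last two terms in parentheses have bounded sums, and $gN\le C$. Therefore

$$d_n\le Cg^2+Cg\sum_{j<n}d_j .$$

Gronwall's inequality gives $d_n\le Cg^2$, and then Eq. (B7) gives $\bar\zeta_n\le Cg$. This closes the induction for small $g$.

### 5. Pressure and fluctuations

Divide the trace in Eq. (B4) into the shells $2\lambda_{j+1}<|D_0|\le2\lambda_j$, for $1\le j<N$, and the remaining ball. On shell $j$, we have $\Xi_{N+1}=\Xi_{j+1}$.

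The contribution of that shell and the constant $E_j$ are analytic in $\mathbb D_{j+1}$ and bounded by $Cg\Omega\lambda_j^2$. Particle-hole symmetry makes them even in $\mu$. By the Schwarz lemma, they change by at most $Cg\Omega\mu^2$ between $\mu$ and any $\mu'\in[\mu/2,\mu]$. The same holds for $E_0$.

The last step obeys the same bound. For $\mu\ge T$, this follows from $\lambda_N\le C\mu$. For $\mu<T$, it follows from analyticity in the disk of radius $T$.

The total error is $Cg(N+1)\Omega\mu^2\le C\Omega\mu^2$. Summing over dyadic intervals proves part (a) of the proposition for $Z_F$ when $\mu\le c_0$.

Next add a small quadratic perturbation $\mathcal B_0$ to $V_0$. It may be complex and need not be translation invariant. Keep the covariances in Eq. (B3) unchanged, and let $\mathcal B_j$ be the resulting change in the effective action, including its two-leg part. Equation (B2) gives

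$$
\|\mathcal B_{j+1}\|_{j+1}\le\big[4\gamma+C(g+\|\mathcal B_j\|_j)\big]\|\mathcal B_j\|_j\le5\gamma\|\mathcal B_j\|_j ,
$$

as long as $\|\mathcal B_j\|_j$ is below a small constant $c'$.

Thus $E_j$ is analytic and bounded by $C\Omega\lambda_j^2$ for $\|\mathcal B_0\|_0<c'(5\gamma)^{-j}$. Its second derivative in a direction of bounded norm is at most $C\Omega\,25^j$. Taking $\mathcal B_0$ proportional to $\langle\phi,s_\alpha\rangle$, and using

$$25^N=\lambda_N^{-1/10}\le h_*^{-1/10},$$

proves part (b) for $Z_F$.

### 6. Boundary conditions

Thread a flux $\vartheta_a$ through chain $a$, distributed as a phase $\vartheta_a/L$ on each bond. Averaging over all fluxes selects zero winding, where all signs are positive. Hence

$$
Z=\int Z_F(\vartheta)\prod_a\frac{d\vartheta_a}{2\pi}.
$$

The flux is a quadratic perturbation of norm $O(\max_a|\vartheta_a|/L)$. By Sec. B 5, $\ln[Z_F(\vartheta)/Z_F(0)]$ is analytic and $O(\Omega)$ for complex $|\vartheta_a|\le c_gL$. Here $c_g>0$ does not depend on $L$. This remains true in the presence of a sufficiently small complex source $\phi$.

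The logarithm is $2\pi$-periodic in each flux. Indeed, at zero source and real flux, time reversal makes $Z_F$ real, and it does not vanish. Periodicity extends to nonzero source by continuity.

Shifting contours now shows that the nonconstant Fourier coefficients in any one flux sum to $O(\Omega e^{-c_gL/2})$. There are $2L$ fluxes, so

$$
\ln Z=\ln Z_F(0)+o_L(1),
$$

uniformly for small complex sources. This transfers both the pressure estimate and, by Cauchy's formula, the variance estimate to $Z$. For $\mu>c_0$, part (a) is immediate because $p^\circ$ and $p_0$ are 1-Lipschitz. The proposition is proved. ∎

## References

[1] Z. Zhang, X. Li, and W. V. Liu, Phys. Rev. A **85**, 053606 (2012); arXiv:1105.3387.

[2] E. Zhao and W. V. Liu, Phys. Rev. Lett. **100**, 160403 (2008); C. Wu, *ibid.* **100**, 200406 (2008).

[3] J. Gukelberger, L. Wang, and L. Pollet, *Ising antiferromagnet in the 2D Hubbard model with mismatched Fermi surfaces*, arXiv:1702.00035.

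[4] Z. Xie, Y.-F. Song, and Y.-Y. He, *Ising phase transitions and thermodynamics of correlated fermions in a two-dimensional spin-dependent lattice potential*, arXiv:2412.20843.

[5] T. Kennedy and E. H. Lieb, Physica A **138**, 320 (1986).

[6] N. Datta, R. Fernández, and J. Fröhlich, J. Stat. Phys. **96**, 545 (1999).

[7] A. Mishra and A. Senthilkumar, *Néel order at strong coupling in the half-filled Hubbard model*, arXiv:2612.23527.

[8] Y. Goto and T. Koma, *Antiferromagnetic long-range order in a lattice fermion model*, arXiv:2508.12421.

[9] C. Kopper, J. Magnen, and V. Rivasseau, Commun. Math. Phys. **169**, 121 (1995).

[10] S. Fabbri and L. Goller, *Chiral long-range order in three Euclidean lattice Gross-Neveu models*, arXiv:2606.13075.

[11] M. Salmhofer and C. Wieczerkowski, J. Stat. Phys. **99**, 557 (2000); arXiv:math-ph/9909002.

[12] W. Pedra and M. Salmhofer, Commun. Math. Phys. **282**, 797 (2008); arXiv:0707.2810.

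[13] G. Benfatto, G. Gallavotti, A. Procacci, and B. Scoppola, Commun. Math. Phys. **160**, 93 (1994).

[14] J. Feldman, H. Knörrer, and E. Trubowitz, Commun. Math. Phys. **247**, 1 (2004).

[15] J. Fröhlich and E. H. Lieb, Commun. Math. Phys. **60**, 233 (1978); J. Fröhlich, R. Israel, E. H. Lieb, and B. Simon, *ibid.* **62**, 1 (1978).

[16] J. L. Lebowitz and O. Penrose, J. Math. Phys. **7**, 98 (1966).
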